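\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cp}{\mathbb{C}P}
\newcommand{\ogw}{\overline{OGW}}
\newcommand{\tr}{\triangle}
\newcommand{\Gd}{\Gamma_\diamond}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Open Gromov-Witten invariants of the Platonic Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all genus zero open Gromov-Witten invariants of the four Platonic Lagrangians, namely the Chiang Lagrangian in $\cp^3$ and its analogues in the quadric, in $V_5$ and in $V_{22}$. The answer is a closed formula. The invariants with only boundary constraints are Taylor coefficients of a modular function at a Heegner point of discriminant $-7$, $-11$, $-19$ or $-43$. The full superpotential is the Legendre transform of an explicit series in the closed invariants.

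For the Chiang Lagrangian, we obtain asymptotics. They show that the patterns of period $8$ and $16$ observed by Hollands, Kosloff, Sela, Shu and Solomon break down in high degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The main result of this paper is a closed formula for the open Gromov-Witten disk invariants of all four Platonic Lagrangians. The first of the four is the Chiang Lagrangian. Its invariants were determined by Hollands, Kosloff, Sela, Shu and Solomon~\cite{HKSSS} through nonlinear recursions, and they proposed the other three cases as a problem. We solve the recursions, treat the remaining cases, and decide several questions raised by their tables. The proofs combine a linearization of the open WDVV equations, counts of disks of Maslov index $2$ and $4$, and complex multiplication.

\subsection{Invariants}\label{ssec:inv}
Let $C \subset \cp^1$ be the set of vertices of an equilateral triangle on a great circle, or of a regular tetrahedron, octahedron or icosahedron. We write $C = \tr, T, O, I,$ and let $N+1$ be the number of vertices. The closure $X$ of the $\mathrm{SL}(2,\C)$-orbit of $C$ in $\mathrm{Sym}^{N+1}\cp^1$ is a smooth Fano threefold of index $r = 12/(N+1)$. The $\mathrm{SU}(2)$-orbit of $C$ is a Lagrangian rational homology sphere $L \subset X$, called \emph{Platonic}~\cite{Smith}. Let $\Delta$ be the characteristic polynomial of small quantum multiplication by $c_1 = c_1(X)$, with the Novikov variable set to $1$, and put $D = 1-4N$. The four cases are as follows.
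\[
\begin{array}{c|ccccl}
C & X & N & r & D & \Delta(\lambda)\\ \hline
\tr & \cp^3 & 2 & 4 & -7 & \lambda^4-256\\
T & \text{quadric} & 3 & 3 & -11 & \lambda^4-108\lambda\\
O & V_5 & 5 & 2 & -19 & \lambda^4-44\lambda^2-16\\
I & V_{22} & 11 & 1 & -43 & \lambda^4-4\lambda^3-88\lambda^2-300\lambda-304
\end{array}
\]
It is convenient to set $\varepsilon = 1$ for $C = I$ and $\varepsilon = 0$ otherwise.

Let $\gamma \in H^2(X,L;\Z)$ be half the Maslov class. It identifies $H_2(X,L;\Z)$ with $\Z$. Let $\Gd \in H^4(X,L;\Z)$ be dual to a small $2$-sphere linking $L$. The open Gromov-Witten invariant $\ogw_{\beta,k}(A_1,\ldots,A_l)$ counts holomorphic disks of degree $\beta$ with $k$ boundary point constraints and interior constraints $A_i$ in the span of $1,\gamma,\gamma^2,\gamma^3,\Gd$. It includes corrections for disk bubbling and, when $k = 0$, for spheres. The sphere corrections depend on a linear form $P$ on $H^4(X,L;\Q)$, which we fix by $P(\Gd) = 1$ and $P(\gamma^2) = 0$. Constraints $\Gd$ can be exchanged for boundary constraints, so all invariants are encoded in the superpotential
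\[
\Omega(s,t) = \sum_{\beta,k,l}\frac{s^k}{k!\,l!}\,\ogw_{\beta,k}(t^{\otimes l}), \qquad t = \sum_{j=0}^3 t_j\gamma^j .
\]

These invariants are due to Solomon-Tukachinsky~\cite{ST1,ST2}. Since $V_5$ and $V_{22}$ are not homogeneous, we use the geometric version of the construction given by Chen~\cite{Chen1,Chen2}. It applies to monotone Lagrangians without virtual techniques, and in dimension six it reduces to Welschinger's counts of multi-disks~\cite{Wel}. Section~\ref{sec:background} lists the properties we need. For $C = \tr$ these invariants coincide with those of~\cite{HKSSS}; see Remark~\ref{rem:same}.

\subsection{Statement of results}
Throughout, $L$ has the orientation and spin structure chosen in Sections~\ref{ssec:top} and~\ref{ssec:deg1}. Let $\eta$ be the Dedekind function and let $E_2$ be the Eisenstein series of weight $2$. On the upper half plane, define
\begin{gather*}
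g(\tau) = \eta(\tau)^2\eta(N\tau)^2, \qquad F(\tau) = \frac{NE_2(N\tau)-E_2(\tau)}{N-1},\\
\lambda(\tau) = \frac{F(\tau)}{g(\tau)} - \frac{12}{5}\varepsilon, \qquad s(\tau) = 2\pi i\,(N\tau^2-\tau+1)\,g(\tau).
\end{gather*}
The function $s$ has a single zero, which is simple, at the Heegner point $\tau_0 = (1+\sqrt D)/2N$.

\begin{thm}\label{thm:main}
For each of the four Platonic Lagrangians and all $\tau$ near $\tau_0$,
\[
\sum_{k \geq 1}\ogw_{k,k}\,\frac{s(\tau)^{k-1}}{(k-1)!} = -\lambda(\tau).
\]
\end{thm}

Table~\ref{table} gives sample values. Its first row agrees with~\cite[Table 1]{HKSSS}.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|cccccc}
$k$ & $1$ & $2$ & $3$ & $4$ & $5$ & $6$\\ \hline
$\tr$ & $-3$ & $-5/4$ & $7/16$ & $3/4$ & $105/256$ & $-85/64$\\
$T$ & $-4$ & $-4/3$ & $2/3$ & $44/27$ & $40/81$ & $-16/3$\\
$O$ & $-6$ & $-2$ & $2$ & $6$ & $0$ & $-52$\\
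$I$ & $-12$ & $-8$ & $30$ & $168$ & $-336$ & $-11200$
\end{tabular}
\medskip
\caption{The invariants $\ogw_{k,k}$.}\label{table}
\end{table}

The same two functions determine the invariants with interior constraints, including the mixed disk and sphere invariants. We show that $\lambda$ is a local coordinate at $\tau_0$ and that $\lambda(\tau_0) = N+1$. Define $S$ near $N+1$ by $S(\lambda(\tau)) = s(\tau)$. Let $\psi$ be the linear map on $H^*(X;\Q)$ taking $c_1^j$ to the function $\psi_j(\lambda)$ given in terms of $S,S',S''$ by~\eqref{eq:psi} below. We regard $t$ as a class on $X$ and write $\star_t$ for the big quantum product.

\begin{thm}\label{thm:full}
For each of the four Platonic Lagrangians, put
\begin{equation}\label{eq:dyson}
\Psi(\lambda,t) = \int_{N+1}^\lambda S + \sum_{j \geq 0}(-\partial_\lambda)^j\!\!\int\limits_{0 \leq \epsilon_1 \leq \cdots \leq \epsilon_{j+1}\leq 1}\!\!\psi\bigl(t\star_{\epsilon_1 t}(t \star_{\epsilon_2 t}\cdots(t\star_{\epsilon_j t}t))\bigr)\,d\epsilon .
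\end{equation}
Then $\Omega(s,t) = \Psi(\lambda,t)-\lambda s$, where $\lambda$ is determined by $\partial_\lambda\Psi(\lambda,t) = s$.
\end{thm}

The geometric input for both theorems consists of three numbers. Following~\cite{HKSSS}, where the case $C = \tr$ is computed, we call them the \emph{basic invariants}.

\begin{thm}\label{thm:basic}
We have $\ogw_{1,1} = -(N+1)$ and $\ogw_{1,0}(\gamma^2) = r(N-1)+2\varepsilon$. For $C = \tr,T,O,I,$ we have $\ogw_{2,0}(\gamma^3) = 64, 54, 52, 100,$ respectively.
\end{thm}

\subsubsection{Relative quantum cohomology}
Let $q$ be the Novikov variable of the class $1 \in H_2(X,L;\Z)$.

\begin{cor}\label{cor:qh}
Put $w = \ogw_{2,2}$ and $c = \Delta(N+1)/w$, so that $c = 140,132,152,344$ in the four cases. The small relative quantum cohomology of $(X,L)$ is
\[
\R[[q]][x,y]\big/\bigl(q^4\Delta(x/q)-cq^2y,\ \ xy-(N+1)qy,\ \ y^2-wq^2y\bigr).
\]
\end{cor}

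For $C = \tr$ this is~\cite[Theorem 3]{HKSSS} after a change of notation, except that the term $\frac{3}{64}q^{1/4}y$ printed there should read $\frac{3}{64}q^{1/2}y$, as the grading requires.

\subsubsection{Failure of periodicity}
In~\cite[Section 1.2.1]{HKSSS}, two patterns are observed for the Chiang Lagrangian in the range $k \leq 32$. The sign of $\ogw_{k,k}$ has period $16$, and the absolute value drops at every multiple of $8$. Both patterns come from an angle that is very close to $3\pi/8$, but not equal to it.

\begin{thm}\label{thm:asym}
For the Chiang Lagrangian, there are real constants $A > 0$, $\rho$, $\varphi$, $\varphi_0$ such that
\[
\ogw_{k,k} = (k-1)!\,k^{-3/2}\rho^{-k}\bigl(A\sin(k\varphi+\varphi_0)+O(1/k)\bigr),
\]
where $2.16 < \rho < 2.17$ and $1.12\cdot 10^{-4} < \varphi - 3\pi/8 < 1.17\cdot 10^{-4}$. Consequently:
\begin{enumerate}
\item\label{it:signs} For every $m \leq 3000$, the invariants $\ogw_{k,k}$ take both signs infinitely often as $k$ runs through any residue class modulo $m$.
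\item\label{it:mono} There are infinitely many $k \in 8\Z$ with $|\ogw_{k-1,k-1}| < |\ogw_{k,k}|$.
\end{enumerate}
\end{thm}

\subsubsection{Denominators}
Two hypotheses are formulated in~\cite[Section 1.3]{HKSSS}. For the Chiang Lagrangian, hypothesis (I) says that all invariants belong to $\Z[1/2]$. Hypothesis (II) says that this property, together with the formal properties of the invariants, allows one of the three basic invariants to be deduced from the other two.

\begin{prop}\label{prop:arith}
For the Chiang Lagrangian, hypothesis \textup{(I)} holds and hypothesis \textup{(II)} fails.
\end{prop}

The first half is an easy consequence of the work of Welschinger and Chen once the two sets of invariants have been identified.

\subsubsection{Related work}
Besides~\cite{HKSSS}, the open WDVV equations have been used to compute the invariants of real loci recursively~\cite{ST2,HT,BT}. See~\cite{HH} for a recent general construction of the invariants and an account of the known computations. We know of no earlier computation for $C = T,O,I$, and of no earlier closed formula for $C = \tr$.

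Dubrovin~\cite{Dub} constructed Landau-Ginzburg superpotentials by inverting periods of a Frobenius manifold. Alcolado~\cite{Alc} and Almeida~\cite{Alm} showed that primitives of such superpotentials solve the open WDVV equations, for $A_n$ singularities and for Hurwitz spaces respectively. Lemma~\ref{lm:legendre} is an elementary converse to this circle of ideas. The modularity of the regularized quantum differential equation of $X$, with the eta product $g$ as a solution, is due to Golyshev~\cite{Gol}. The classification of disks that we use is due to Evans-Lekili~\cite{EL} and Smith~\cite{Smith}. The idea that integrality might replace orientation computations was suggested in~\cite[Section 1.2.7]{HKSSS}, and we carry it out in Section~\ref{sec:basic}.

\subsection{Directions for future research}
We have not proved that $\varphi/\pi$ is irrational. That would remove the restriction $m \leq 3000$ from Theorem~\ref{thm:asym}.

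In all four cases $\Delta(N+1) = D\cdot(r\,\ogw_{2,2})^2$. The numbers $|r\,\ogw_{2,2}| = 5,4,4,8$ are the orders of the integral Floer cohomology groups found in~\cite{EL,Smith}. It would be interesting to explain this, and to know whether every Lagrangian rational homology sphere in one of these threefolds gives rise to a point of complex multiplication.

\subsection{Outline}
Sections~\ref{sec:background} and~\ref{sec:platonic} collect what we need about the invariants and the Lagrangians. Section~\ref{sec:linear} reduces the open WDVV equations to a linear ordinary differential equation of third order. Section~\ref{sec:basic} finds its initial values and proves Theorem~\ref{thm:basic}. Section~\ref{sec:modular} solves it and proves Theorems~\ref{thm:main} and~\ref{thm:full}. Sections~\ref{sec:qh}, \ref{sec:asym} and~\ref{sec:arith} prove Corollary~\ref{cor:qh}, Theorem~\ref{thm:asym} and Proposition~\ref{prop:arith}.

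\section{Background}\label{sec:background}

\subsection{Invariants}\label{ssec:enum}
We recall the description of the invariants from~\cite[Section 4.1]{Wel} and~\cite[Section 1]{Chen2}. Let $\beta > 0$. Fix a generic compatible almost complex structure $J$, a generic set of $k$ points of $L$, and generic pseudocycles in $X\setminus L$ dual to $A_1,\ldots,A_l$. A \emph{multi-disk} is a finite collection of $J$-holomorphic disks of total degree $\beta$, among which the constraints are distributed. Its weight is a sum over the trees whose vertices are its disks. Each tree contributes the product, over its edges, of the linking numbers of the corresponding boundaries. In particular, a single disk has weight $1$.

The invariant $\ogw_{\beta,k}(A_1,\ldots,A_l)$ is the signed, weighted count of multi-disks, plus a sphere term when $k = 0$ and $r \mid \beta$. This term is the sum of $\pm P([\Sigma])$ over the $J$-holomorphic spheres $\Sigma$ of Chern number $\beta$ that meet the constraints. Here $[\Sigma] \in H_2(X\setminus L) \simeq H^4(X,L)$, and the sign is the one that $\Sigma$ has in the closed invariant.

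We will see that $H_1(L;\Z) \simeq \Z/r$. So linking numbers lie in $\frac1r\Z$, and
\begin{equation}\label{eq:int}
\ogw_{k,k} \in \Z[1/r].
\end{equation}

\subsection{Axioms and WDVV equations}
Subscripts denote derivatives. For classes $u,v$, we form $u\star v = u \star_t v$ in the quantum cohomology of $X$ and lift the result to the span of the $\gamma^j$. The following is contained in~\cite[Section 1]{Chen2}, in particular Corollaries 1.2 and 1.3 there. Compare~\cite[Section 2]{HKSSS}.

\begin{prop}\label{prop:axioms}
The invariants have the following properties.
\begin{enumerate}
\item \textup{(Degree)} $\ogw_{\beta,k}(A_1,\ldots,A_l) = 0$ unless $\beta = k + \sum_i(|A_i|/2-1)$.
\item \textup{(Unit and zero)} The only non-zero invariants with $\beta = 0$ or with a constraint $1$ are $\ogw_{0,1}(1) = -1$ and $\ogw_{0,0}(A_1,A_2) = P(A_1A_2)$.
\item \textup{(Divisor)} $\ogw_{\beta,k}(\gamma,A_1,\ldots,A_l) = \beta\,\ogw_{\beta,k}(A_1,\ldots,A_l)$ for $\beta \neq 0$.
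\item\label{it:wall} \textup{(Wall-crossing)} $\ogw_{\beta,k}(\Gd,A_1,\ldots,A_l) = -\ogw_{\beta,k+1}(A_1,\ldots,A_l)$.
\item \textup{(Open WDVV)} For all $u,v,$
\begin{equation}\label{eq:wdvv}
\Omega_{ss}\Omega_{uv} = \Omega_{su}\Omega_{sv}+\partial_{u\star v}\Omega_s .
\end{equation}
Moreover, the relative quantum product is associative.
\end{enumerate}
\end{prop}

In~\cite{Chen2}, the form $P$ appears as a linking number with $L$, and~\ref{it:wall} is stated for $k > 0$ or $r \nmid \beta$. The remaining case of~\ref{it:wall} and the normalization $P(\Gd) = 1$ follow from~\eqref{eq:wdvv} with $u = \Gd$, because $\Omega_{ss} \neq 0$ by Lemma~\ref{lm:w1}.

Let $E = \partial_{t_1}+\sum_j(1-j)t_j\partial_{t_j}$. The first three axioms give
\begin{equation}\label{eq:euler}
\partial_{t_0}\Omega = -s, \qquad E\Omega = s\Omega_s .
\end{equation}

\subsection{Quantum cohomology}
In the basis $1,c_1,c_1^2,c_1^3$, small quantum multiplication by $c_1$ has the following matrix~\cite{BM,Gol}.
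\[
M = \begin{pmatrix} 0 & a_{01} & a_{02} & a_{03}\\ 1 & a_{11} & a_{12} & a_{02}\\ 0 & 1 & a_{11} & a_{01}\\ 0&0&1&0\end{pmatrix},
\qquad
\begin{array}{c|ccccc|c}
 & a_{11} & a_{01} & a_{12} & a_{02} & a_{03} & \kappa\\ \hline
\tr & 0&0&0&0&256&0\\
T & 0&0&0&54&0&0\\
O & 0&12&20&0&160&-4\\
I & 2&24&44&198&880&-8
\end{array}
\]
Here $\kappa = a_{12}-2a_{01}-a_{11}^2$. The anticanonical degree is $\int_X c_1^3 = 2Nr^2$. In particular, the number of rational curves of Chern number $4$ through two points is $a_{03}/(8Nr^2)$, which is $1$ for $V_5$ and $10$ for $V_{22}$. For $V_{22}$, the number of lines meeting a cycle dual to $c_1^2$ is $22a_{11} = 44$.

\section{The Platonic Lagrangians}\label{sec:platonic}

\subsection{Geometric construction}
We recall the following from~\cite[Section 3]{Smith}. The complement of the open orbit in $X$ is an anticanonical divisor $Y$. It consists of the configurations in which at least $N$ points coincide. Let $Z \subset Y$ be the curve on which all $N+1$ points coincide. The Maslov index of a disk is twice its intersection number with $Y$. The hyperplane class of $\mathrm{Sym}^{N+1}\cp^1$ restricts to $c_1/r$. For $C = O,I$, the antipodal map induces an antiholomorphic involution of $X$ that fixes $L$ pointwise.

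\subsection{Topological lemmas}\label{ssec:top}
The map $(a,b) \mapsto [a,\ldots,a,b]$ is a homeomorphism $\cp^1\times\cp^1 \to Y$. It pulls the hyperplane bundle back to $\mathcal O(N,1)$. Let $h_1,h_2 \in H_2(Y;\Z)$ be the classes of $\{a\}\times\cp^1$ and $\cp^1\times\{b\}$. They have degrees $1$ and $N$.

\begin{lm}\label{lm:top}
The class $\gamma$ identifies $H_2(X,L;\Z)$ with $\Z$, and $H_1(L;\Z) \simeq \Z/r$. Duality identifies $H^4(X,L;\Z)$ with $\Z h_1\oplus\Z h_2$. For one of the two orientations of $L$,
\[
\gamma^2 = r(Nh_1+h_2), \qquad \Gd = Nh_1-h_2, \qquad [Z] = h_1+h_2 .
\]
\end{lm}
\begin{proof}
By polar decomposition, $X\setminus Y$ deformation retracts to $L$. Hence
\[
H^j(X,L;\Z) \simeq H^j(X,X\setminus Y;\Z) \simeq H_{6-j}(Y;\Z).
\]
So $H^2(X,L;\Z)$ is generated by the dual $\gamma$ of $Y$, and $H^3(X,L;\Z) = 0$. This gives the claim about $H_2(X,L;\Z)$. The image of $H_2(X;\Z)$ in this group is $r\Z$, which gives the claim about $H_1(L;\Z)$.

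The class $\gamma^2$ is dual to $c_1\cap[Y] = r(Nh_1+h_2)$, and $Z$ is the diagonal. Finally, $\Gd$ generates the kernel of $H^4(X,L;\Z) \to H^4(X;\Z)$, so $\Gd = \pm(Nh_1-h_2)$. Reversing the orientation of $L$ changes this sign.
\end{proof}

We fix the orientation of Lemma~\ref{lm:top}. Then
\begin{equation}\label{eq:Z}
P(h_1) = \frac1{2N}, \qquad 2N[Z] = \frac{N+1}{r}\,\gamma^2-(N-1)\Gd .
\end{equation}

\subsection{Classification of holomorphic disks}
Let $J_0$ be the complex structure of $X$. The first assertion below is~\cite[Lemma 3.2]{EL}. The rest is contained in Lemmas 3.7 and 4.10, Proposition 4.2, and Corollaries 4.13, 4.14 and 4.21 of~\cite{Smith}. See also~\cite[Section 5]{HKSSS}.

\begin{prop}\label{prop:disks}
All $J_0$-holomorphic disks with boundary on $L$ are regular. Furthermore:
\begin{enumerate}
\item\label{it:m2} The disks of degree $1$ with one boundary marked point form a single $\mathrm{SU}(2)$-orbit, which covers $L$ with $N+1$ sheets. The disks through $x \in L$ correspond to the vertices of the configuration $x$. The boundary of each is traced out by rotating $x$ about that vertex, always in the same sense. These disks are disjoint from $Z$.
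\item\label{it:m4} Exactly one disk of degree $2$ passes through a given point of $Z$, and the interior evaluation map is a submersion there.
\end{enumerate}
\end{prop}

\begin{lm}\label{lm:lines}
For $C = I$, every line in $X$ lies in $Y$ and has class $h_1$.
\end{lm}
\begin{proof}
A rational curve meeting the open orbit is free, so it has Chern number at least $2$. A curve of degree $1$ with respect to $\mathcal O(11,1)$ has class $h_1$.
\end{proof}

\section{Linearization of the open WDVV equations}\label{sec:linear}

Abbreviate
\[
w_k = \ogw_{k,k}, \qquad \lambda_0 = -w_1, \qquad B = \ogw_{1,0}(\gamma^2), \qquad B' = \ogw_{2,0}(\gamma^3).
\]
In this section $\lambda$ is an independent variable. We assume that $\Delta(\lambda_0) \neq 0$, which is verified in Lemma~\ref{lm:w1}.

\begin{lm}\label{lm:w2}
If $\Delta(\lambda_0) \neq 0$, then $w_2 \neq 0$.
\end{lm}
\begin{proof}
Let $\ell(v) = \Omega_{sv}(0,0)$. Then $\ell(1) = -1$ and $\ell(\gamma) = -\lambda_0$. Suppose $w_2 = \Omega_{ss}(0,0)$ vanishes. Then~\eqref{eq:wdvv} with $u = \gamma$ gives $\ell(Mv) = \lambda_0\ell(v)$ for all $v$. So $\lambda_0$ is an eigenvalue of $M$, a contradiction.
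\end{proof}

It follows that the equation $\Omega_s(s,t) = -\lambda$ has a unique solution $s = \tilde S(\lambda,t)$ in formal power series in $\lambda-\lambda_0$ and $t$ without constant term. Define the Legendre transform
\[
\Psi(\lambda,t) = \Omega(\tilde S,t)+\lambda\tilde S .
\]
Then $\Psi_\lambda = \tilde S$ and $\Psi_v = \Omega_v$.

\begin{lm}\label{lm:legendre}
Equations~\eqref{eq:wdvv} and~\eqref{eq:euler} are equivalent to the linear equations
\begin{equation}\label{eq:linear}
\Psi_{uv} = -\partial_\lambda\Psi_{u\star v}, \qquad \partial_{t_0}\Psi = -\Psi_\lambda, \qquad E\Psi = -\lambda\Psi_\lambda .
\end{equation}
\end{lm}
\begin{proof}
Differentiating $\Omega_s(\tilde S,t) = -\lambda$ gives $\tilde S_v = -\Omega_{sv}/\Omega_{ss}$. Therefore
\[
\Psi_{uv} = \Omega_{uv}-\frac{\Omega_{su}\Omega_{sv}}{\Omega_{ss}}, \qquad -\partial_\lambda\Psi_{u\star v} = -\tilde S_{u\star v} = \frac{\partial_{u\star v}\Omega_s}{\Omega_{ss}} .
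\]
This proves the first equivalence. The other two are immediate.
\end{proof}

Put $S(\lambda) = \tilde S(\lambda,0)$ and $\psi(v) = \Psi_v(\lambda,0)$, and let $\psi_j = \psi(\gamma^j)$.

\begin{lm}\label{lm:dyson}
The series $\Psi$ is given by~\eqref{eq:dyson} with $\lambda_0$ in place of $N+1$.
\end{lm}
\begin{proof}
Since $\Omega(0,0) = 0$, we have $\Psi(\lambda,0) = \int_{\lambda_0}^\lambda S$. Also $\Psi(\lambda,t)-\Psi(\lambda,0) = \int_0^1\Psi_t(\lambda,\epsilon t)\,d\epsilon$, where $\Psi_t$ is the derivative in the direction of the vector $t$. By~\eqref{eq:linear}, for any vector $v$,
\[
\Psi_v(\lambda,\epsilon t) = \psi(v)-\partial_\lambda\int_0^\epsilon\Psi_{t\star_{\epsilon' t}v}(\lambda,\epsilon' t)\,d\epsilon' .
\]
Iterate this identity. Each step raises the order in $t$, so the iteration converges formally.
\end{proof}

Define the polynomials
\[
m = \lambda-a_{11}, \qquad p = \lambda m-a_{01}, \qquad \chi = mp-a_{12}\lambda-a_{02}.
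\]
Then $\Delta = p^2-a_{12}\lambda^2-2a_{02}\lambda-a_{03}$ and $\Delta' = 2(\chi+\lambda p)$.

\begin{prop}\label{prop:ode}
The series $S$ satisfies
\begin{equation}\label{eq:ode}
\bigl(\Delta S''+\tfrac12\Delta'S'\bigr)'+(\lambda^2+\kappa)S'+\lambda S = 0,
\end{equation}
and
\begin{equation}\label{eq:psi}
\begin{aligned}
\psi_0 &= -S, & \psi_2 &= \Delta S''+\tfrac12\Delta'S'+(a_{11}m+a_{12}-a_{01})S,\\
\psi_1 &= -\lambda S, \qquad & \psi_3 &= -\tfrac12\bigl(\Delta S'+\chi S+\lambda\psi_2\bigr).
\end{aligned}
\end{equation}
\end{prop}
\begin{proof}
The last two equations of~\eqref{eq:linear} at $t = 0$ give $\psi_0$ and $\psi_1$. Differentiate the last equation by $t_j$, set $t = 0$, and use the first. We obtain
\begin{equation}\label{eq:system}
\psi'\bigl((\lambda-M)\gamma^j\bigr) = (j-1)\psi_j, \qquad j = 0,\ldots,3,
\end{equation}
where $\psi'$ takes $\gamma^i$ to $\psi_i'$. For $j = 1,2,3,$ these equations read
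\begin{align*}
\psi_2' &= m\psi_1'-a_{01}\psi_0' = -pS'-mS,\\
\psi_3' &= m\psi_2'-a_{12}\psi_1'-a_{02}\psi_0'-\psi_2 = -\chi S'-(m^2-a_{12})S-\psi_2,\\
2\psi_3 &= \lambda\psi_3'-a_{01}\psi_2'-a_{02}\psi_1'-a_{03}\psi_0' = -\Delta S'-\chi S-\lambda\psi_2 .
\end{align*}
The third line is the formula for $\psi_3$. Differentiating it and comparing with the first two lines gives
\[
\psi_2 = \Delta S''+(\Delta'-\chi-\lambda p)S'+(p-m^2+a_{12})S,
\]
which is the formula for $\psi_2$. Substituting this in the first line gives~\eqref{eq:ode}.
\end{proof}

\begin{cor}\label{cor:init}
The series $S$ is the unique solution of~\eqref{eq:ode} such that, at $\lambda = \lambda_0$,
\begin{equation}\label{eq:init}
S = 0, \qquad S' = -1/w_2, \qquad \Delta S''+\tfrac12\Delta'S' = B.
\end{equation}
Moreover,
\begin{align}
w_2\,(\lambda_0B+2B') &= \Delta(\lambda_0), \label{eq:rel1}\\
\Delta(\lambda_0)\,w_3 &= -w_2^2\bigl(Bw_2+\tfrac12\Delta'(\lambda_0)\bigr). \label{eq:rel2}
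\end{align}
In particular, $\Omega$ is determined by $\lambda_0$, $B$ and $B'$.
\end{cor}
\begin{proof}
The series $S$ is inverse to $-\sum_k w_ks^{k-1}/(k-1)!$. So $S'(\lambda_0) = -1/w_2$ and $S''(\lambda_0) = -w_3/w_2^3$. Also $\psi_2(\lambda_0) = B$ and $\psi_3(\lambda_0) = B'$. Now evaluate~\eqref{eq:psi} at $\lambda_0$, and note that $\lambda_0$ is a regular point of~\eqref{eq:ode}. The last claim follows from Lemma~\ref{lm:dyson}.
\end{proof}

\section{Computation of basic invariants}\label{sec:basic}

We count disks only up to sign and let~\eqref{eq:int} determine the signs. The counts are made with $J_0$. In each case the disks counted are cut out transversally and no nodal configuration satisfies the constraints. By Gromov compactness, the counts are then the same for a generic $J$ close to $J_0$.

\subsection{Invariants of degree one}\label{ssec:deg1}

\begin{lm}\label{lm:w1}
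We have $\lambda_0 = \sigma(N+1)$ with $\sigma = \pm1$. Moreover, $\Delta(\lambda_0) \neq 0$ and $w_2 \neq 0$.
\end{lm}
\begin{proof}
By Lemma~\ref{lm:lines}, no sphere of Chern number $1$ meets $L$. So the first claim follows from Proposition~\ref{prop:disks}\ref{it:m2}, all $N+1$ disks having the same sign because the covering is connected. The values of $\Delta(N+1)$ are $-175,-176,-304,-2752$, and those of $\Delta(-N-1)$ are $-175,688,-304,18272$. Now apply Lemma~\ref{lm:w2}.
\end{proof}

For $C = \tr,O$, there are two spin structures on $L$, and they give opposite signs to disks of odd degree. We choose the one with $\sigma = 1$. For $C = T,I$, the spin structure is unique, and we show below that $\sigma = 1$.

\begin{lm}\label{lm:B}
$B = \sigma r(N-1)+2\varepsilon$.
\end{lm}
\begin{proof}
Disks of degree $1$ avoid $Z$, so only spheres contribute to $\ogw_{1,0}([Z])$. There are none unless $C = I$. In that case, for $J$ close to $J_0$, every sphere of Chern number $1$ has class $h_1$ in $H_2(X\setminus L)$ by Lemma~\ref{lm:lines}. Since $Z$ has degree $12$, the signed number of these spheres meeting $Z$ is $\frac{12}{22}\cdot 44 = 24$. By~\eqref{eq:Z}, we get $2N\,\ogw_{1,0}([Z]) = 24\varepsilon$ in all cases.

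On the other hand, wall-crossing gives $\ogw_{1,0}(\Gd) = \lambda_0$. So~\eqref{eq:Z} yields
\[
24\varepsilon = (N+1)\bigl(B/r-\sigma(N-1)\bigr). \qedhere
\]
\end{proof}

\subsection{The triangle and the tetrahedron}

\begin{lm}\label{lm:tT}
For $C = \tr,T$, we have $\sigma = 1$, and $w_2 = -5/4,-4/3$ respectively.
\end{lm}
\begin{proof}
As in~\cite{HKSSS}, compute $\ogw_{2,0}(\mathrm{pt})$ using a point of $Z$. There are no spheres of Chern number at most $2$, and disks of degree $1$ avoid $Z$. So Proposition~\ref{prop:disks}\ref{it:m4} gives $\ogw_{2,0}(\mathrm{pt}) = \pm1$. That is, $B' = \pm2Nr^2$.

For $C = \tr$, equation~\eqref{eq:rel1} gives $w_2 = -175/(12\pm128)$, which is $-5/4$ or $175/116$. For $C = T$, it gives $w_2 = \Delta(4\sigma)/(24\pm108)$. This is $-4/3$ or $44/21$ if $\sigma = 1$, and $172/33$ or $-172/21$ if $\sigma = -1$. In each case only the first value is allowed by~\eqref{eq:int}.
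\end{proof}

\subsection{The octahedron and the icosahedron}

\begin{lm}\label{lm:bound}
For $C = O,I$, the invariant $w_2$ is an integer. We have $|w_2| \leq 2$ for $O$ and $|w_2| \leq 20$ for $I$.
\end{lm}
\begin{proof}
Let $x_1,x_2 \in X$ be general points. We use standard facts on free curves~\cite[Section II.3]{Kol}. A rational curve through one of the points is free, so it has Chern number at least $2$. A rational curve through both is very free, so it has Chern number at least $4$. There are finitely many curves of Chern number $2$ through each point, and those through $x_1$ are disjoint from those through $x_2$.

It follows that every genus zero stable map of Chern number $4$ through $x_1$ and $x_2$ is irreducible, birational onto its image, and unobstructed. Hence the number of such maps is the closed invariant $n$, where $n = 1$ for $O$ and $n = 10$ for $I$.

Since $L$ is Zariski dense in $X$, we may take $x_1,x_2 \in L$. We may also assume that $(x_1,x_2)$ is a regular value of the evaluation map on disks of degree $2$. Using the involution, double a stable disk of degree $2$ whose boundary passes through $x_1$ and $x_2$. The result is one of the $n$ maps above. So no such disk is nodal, and there are at most $2n$ of them.

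The remaining multi-disks consist of a disk of degree $1$ through $x_1$ and a disk of degree $1$ through $x_2$. Their boundaries are disjoint, since their doubles are. All these multi-disks have the same sign. So they contribute $\pm\mathrm{lk}(b_1,b_2)$, where $b_i$ is the sum of the boundaries of the $N+1$ disks through $x_i$. The octahedron and the icosahedron are centrally symmetric. By Proposition~\ref{prop:disks}\ref{it:m2}, opposite vertices give the same boundary circle with opposite orientations. Thus $b_i = 0$ as a cycle, and these multi-disks contribute zero.
\end{proof}

\begin{lm}\label{lm:OI}
For $C = O,I$, we have $\sigma = 1$, and $w_2 = -2,-8$ respectively.
\end{lm}
\begin{proof}
We combine~\eqref{eq:rel2} with~\eqref{eq:int} for $k = 3$. Recall that $w_2 \neq 0$. For $C = O$, equation~\eqref{eq:rel2} reads
\[
16\cdot19\,w_3 = w_2^2\,(8w_2+168).
\]
Since $|w_2| \leq 2$, we must have $19 \mid w_2+21$. So $w_2 = -2$.

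For $C = I$ and $\sigma = -1$, we have $B = -8$, and the equation reads
\[
32\cdot571\,w_3 = w_2^2\,(8w_2+3414).
\]
The number $571$ is prime and $3414 = 6\cdot571-12$. So $571 \mid 2w_2-3$, which is impossible for $|w_2| \leq 20$. Hence $\sigma = 1$ and $B = 12$, and the equation reads
\[
64\cdot43\,w_3 = w_2^2\,(12w_2+1386).
\]
This forces $w_2 \equiv -8 \pmod{43}$, so $w_2 = -8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basic}]
We have shown that $\sigma = 1$ in all cases. Lemmas~\ref{lm:w1} and~\ref{lm:B} give the first two invariants. The third follows from~\eqref{eq:rel1} and the values of $w_2$.
\end{proof}

\begin{rem}\label{rem:same}
For $C = \tr$, the constraints used in~\cite{HKSSS} are $\Gamma_j = \gamma^j/4^j$, and the form $P$ is the same as ours. The invariants considered there satisfy Proposition~\ref{prop:axioms}. By~\cite[Theorem 2]{HKSSS}, they have $(\lambda_0,B,B') = (3,4,64)$. By Corollary~\ref{cor:init}, they coincide with the invariants considered here.
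\end{rem}

\section{Modular parameterization}\label{sec:modular}

From now on, $\lambda$ and $s$ also denote the functions of $\tau$ defined in the introduction. In this section and in Section~\ref{sec:asym}, we write $q = e^{2\pi i\tau}$ and
\[
\theta = \frac{1}{2\pi i}\frac{d}{d\tau}, \qquad \delta = -\frac rg\,\theta .
\]
We refer to~\cite{Zag} for the standard facts on modular forms used below.

\subsection{The differential equation}
The next lemma is a form of a result of Golyshev~\cite{Gol}. We include a proof to fix the normalizations.

\begin{lm}\label{lm:mod}
We have $(\delta\lambda)^2 = \Delta(\lambda)$ and $(\delta g)^2-2g\,\delta^2g = (\lambda^2+\kappa)g^2$.
\end{lm}
\begin{proof}
The function $g^r$ is a cusp form of weight $2r$ for $\Gamma_0(N)$ with no zeros in the upper half plane. So $g$ has weight $2$ and a multiplier $\nu$ with $\nu^r = 1$. The function $F$ is a modular form of weight $2$ for $\Gamma_0(N)$. Both $F$ and $g$ change sign under the Fricke involution. Put
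\[
R = \frac{(\delta g)^2-2g\,\delta^2g}{g^2} = r^2\,\frac{3(\theta g)^2-2g\,\theta^2g}{g^4}.
\]
The last numerator is a multiple of the second Rankin-Cohen bracket of $g$ with itself. Therefore $\lambda$, $(\delta\lambda)^2$ and $R$ are holomorphic functions of weight zero that are invariant under the Fricke involution. Their multipliers are $\nu^{-1}$, $\nu^{-4}$ and $\nu^{-2}$.

The polynomial $\Delta$ involves only powers $\lambda^j$ with $j \equiv 4 \pmod r$, and $\kappa = 0$ unless $r \mid 2$. So the $r$th powers of $(\delta\lambda)^2-\Delta(\lambda)$ and $R-\lambda^2-\kappa$ are invariant under the group generated by $\Gamma_0(N)$ and the Fricke involution. This group has one cusp, so it suffices to show that both functions vanish there.

Put $x = q^{1/r}$. The expansions are as follows, modulo $x^5$ in the first two columns and modulo $x^3$ in the third.
{\small
\[
\begin{array}{c|l|l|l}
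N & x\lambda & x^4(\delta\lambda)^2 & x^2R\\ \hline
2 & 1+26q & 1-152q & 1\\
3 & 1+14q & 1-52q & 1\\
5 & 1+8q+35q^2 & 1-12q-196q^2 & 1+12q\\
11 & 1+2q+17q^2+46q^3+116q^4 & 1+4q-20q^2-280q^3-1514q^4 & 1+4q+30q^2
\end{array}
\]
}%
Substituting the first column in $\Delta(\lambda)$ and $\lambda^2+\kappa$ gives the other two.
\end{proof}

\begin{cor}\label{cor:solves}
Wherever $\lambda$ is a local coordinate, $s$ is a solution of~\eqref{eq:ode}.
\end{cor}
\begin{proof}
Write $s = 2\pi i\,Qg$ with $Q = N\tau^2-\tau+1$. The Leibniz rule and Lemma~\ref{lm:mod} give
\[
2s\,\delta^2s-(\delta s)^2+(\lambda^2+\kappa)s^2 = r^2\bigl(2QQ''-(Q')^2\bigr) = -r^2D.
\]
Differentiate with respect to $\lambda$ and divide by $2s$. By Lemma~\ref{lm:mod}, we have $\delta^2 = \Delta\,\partial_\lambda^2+\frac12\Delta'\partial_\lambda$. So the result is~\eqref{eq:ode}.
\end{proof}

\subsection{Values at the Heegner point}

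\begin{lm}\label{lm:cm}
The function $\lambda$ is a local coordinate at $\tau_0$, and at that point
\[
\lambda = N+1, \qquad \frac{d\lambda}{ds} = -w_2, \qquad \delta^2s = B.
\]
\end{lm}
\begin{proof}
Let $\alpha = N\tau_0 = (1+\sqrt D)/2$. Then
\[
\alpha\bar\alpha = N, \qquad \alpha+\bar\alpha = 1, \qquad \alpha-\bar\alpha = \sqrt D, \qquad \tau_0 = -1/(\alpha-1).
\]
Let $E_2^* = E_2-3/(\pi\im\tau)$. Put $e_2 = E_2^*(\alpha)$, $e_4 = E_4(\alpha)$ and $h = |\eta(\alpha)|^4$. Since $e^{2\pi i\alpha}$ is a small negative number, $e_2$ is real, $e_4 > 0$, and $\eta(\alpha)^4 = e^{\pi i/6}h$. The transformation laws give
\[
E_2^*(\tau_0) = \bar\alpha^2e_2, \qquad E_4(\tau_0) = \bar\alpha^4e_4, \qquad \eta(\tau_0)^2 = e^{\pi i/3}\bar\alpha\,\eta(\alpha)^2 .
\]

Let $\hat\theta = \theta-k/(4\pi\im\tau)$ be the Maass-Shimura derivative in weight $k$. It satisfies $12\,\hat\theta(\eta^2) = E_2^*\eta^2$ and $12\,\hat\theta E_2^* = (E_2^*)^2-E_4$. The formula for $F$ is unchanged if $E_2$ is replaced with $E_2^*$. So, at $\tau_0$,
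\begin{equation}\label{eq:cmvals}
g = i\bar\alpha h, \qquad \frac{\hat\theta g}{g} = \frac{\bar\alpha e_2}{12}, \qquad F = \frac{\bar\alpha\sqrt D\,e_2}{N-1}, \qquad \hat\theta F = \frac{\bar\alpha^2\sqrt D\,(e_2^2-e_4)}{12(N-1)} .
\end{equation}
It follows that
\[
\frac{\theta\lambda}{g} = \frac{g\,\hat\theta F-F\,\hat\theta g}{g^3} = \frac{\sqrt D}{12(N-1)}\cdot\frac{e_4}{h^2}.
\]
Now $e_4/h^2 = |j(\alpha)|^{1/3}$, and the classical singular moduli for $D = -7,-11,-19,-43$ are
\[
j(\alpha) = -15^3,\ -32^3,\ -96^3,\ -960^3 .
\]
Hence $e_4/(12(N-1)h^2) = 5/4,\,4/3,\,2,\,8$. By Lemmas~\ref{lm:tT} and~\ref{lm:OI}, this number is $-w_2$. Since $\theta s = \sqrt D\,g$ at $\tau_0$, we obtain $d\lambda/ds = -w_2 \neq 0$.

Next, Lemma~\ref{lm:mod} gives $\Delta(\lambda(\tau_0)) = r^2w_2^2D$. In all four cases this equals $\Delta(N+1)$. The polynomial $\Delta$ is increasing on $[N+\frac12,\infty)$. So, to prove $\lambda(\tau_0) = N+1$, it is enough to show that $\lambda(\tau_0)$ lies in this interval. We have $E_2(\alpha) > 1$ and $h < 1.01\,e^{-\pi\sqrt{|D|}/6}$. By~\eqref{eq:cmvals},
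\[
\frac Fg(\tau_0) = \frac{\sqrt{|D|}\,e_2}{(N-1)h} > \frac{0.99\,\bigl(\sqrt{|D|}-6/\pi\bigr)\,e^{\pi\sqrt{|D|}/6}}{N-1}.
\]
The right side exceeds $2.9$, $3.9$, $5.9$, $14.2$ in the four cases, which suffices.

Finally, $\delta s = -r(Q'+2\pi i\,Q\,\theta g/g)$. At $\tau_0$ we have $Q = 0$, $Q' = \sqrt D$ and $Q''/(2\pi iQ') = -1/(2\pi\im\tau_0)$. Therefore
\[
\delta^2s = r^2\sqrt D\,\frac{\hat\theta g}{g^2} = \frac{r^2(N-1)}{12}\cdot\frac Fg = \frac{r^2(N-1)}{12}\Bigl(N+1+\frac{12}5\varepsilon\Bigr) = r(N-1)+2\varepsilon .
\]
This equals $B$ by Theorem~\ref{thm:basic}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:full}]
By Corollary~\ref{cor:solves} and Lemma~\ref{lm:cm}, the germ of $s$ as a function of $\lambda$ solves~\eqref{eq:ode} with the initial values~\eqref{eq:init}. By Corollary~\ref{cor:init}, its Taylor series is the series $S$ of Section~\ref{sec:linear}. Inverting $S$ gives Theorem~\ref{thm:main}. Lemma~\ref{lm:dyson} and Proposition~\ref{prop:ode} then give Theorem~\ref{thm:full}.
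\end{proof}

\section{Small relative quantum cohomology}\label{sec:qh}

\begin{proof}[Proof of Corollary~\ref{cor:qh}]
The small relative quantum product of $u$ and $v$ is the lift of their small quantum product in $X$, plus $\sum_\beta q^\beta\,\ogw_{\beta,0}(u,v)\,\Gd$; see~\cite[Section 2.7]{HKSSS}. Let $x = \gamma$ and $y = \Gd$. Wall-crossing and the degree and divisor axioms give
\[
xy = (N+1)qy, \qquad y^2 = w_2q^2y.
\]
The multiples of $y$ form an ideal, and the quotient is the small quantum cohomology of $X$. So $1,x,x^2,x^3,y$ is a basis over $\R[[q]]$. By the grading, $q^4\Delta(x/q) = cq^2y$ for some $c \in \R$. Multiplying by $y$ gives $\Delta(N+1) = cw_2$.

Thus the ring in the statement maps to the relative quantum cohomology. It is spanned by $1,x,x^2,x^3,y$, which map to a basis. So the map is an isomorphism.
\end{proof}

\section{Asymptotics}\label{sec:asym}

In this section $C = \tr$. The function $\lambda$ is holomorphic on the upper half plane, and $s$ vanishes only at $\tau_0$. So Theorem~\ref{thm:main} and the residue theorem give, for $n \geq 1$,
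\[
\ogw_{n+1,n+1} = -\frac{(n-1)!}{2\pi i}\oint s^{-n}\,d\lambda
\]
for any contour that winds once around $\tau_0$.

Let $\iota(\tau) = 1/(2\bar\tau)$ be the reflection in the circle $|\tau|^2 = 1/2$, which passes through $\tau_0$. The Fricke involution and complex conjugation give $\lambda\circ\iota = \bar\lambda$ and $s\circ\iota = \bar s$. Let $\mathcal P$ be a path outside this circle that starts on the circle to the right of $\tau_0$ and ends on it to the left of $\tau_0$. Then
\begin{equation}\label{eq:contour}
\ogw_{n+1,n+1} = -\frac{(n-1)!}{\pi}\im\int_{\mathcal P}s^{-n}\,d\lambda .
\end{equation}

Write $\tau = \frac14+iy$ with $y$ complex, so that $q = ie^{-2\pi y}$. Then
\[
s = 4\pi e^{-3\pi i/8}\bigl(y^2-\tfrac7{16}\bigr)e^{-\pi y/2}\,\Pi, \qquad \Pi = \prod_{j\geq1}(1-q^j)^2(1-q^{2j})^2 .
\]
Put $f(y) = \log(y^2-\frac7{16})-\frac{\pi y}2$ and $h(y) = \log\Pi$. The function $f$ has a critical point at
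\[
y_1 = \frac2\pi+\sqrt{\frac4{\pi^2}+\frac7{16}} = 1.55465\ldots,
\]
and $e^{f(y_1)} = 0.1721\ldots$, while $e^{-2\pi y_1} = 5.724\ldots\cdot10^{-5}$.

\begin{lm}\label{lm:saddle}
The function $s$ has a critical point $y_*$ with $|y_*-y_1| < 10^{-3}$. The critical value is $\rho e^{-i\varphi}$, where $\rho$ and $\varphi$ satisfy the bounds of Theorem~\ref{thm:asym} and $\rho/4\pi < 0.173$.
\end{lm}
\begin{proof}
We have $h = -2q-\sum_{j\geq2}b_jq^j$ with $0 < b_j \leq 4j$. For $\re y \geq y_1-10^{-3}$, we have $|q| < 5.8\cdot10^{-5}$, so
\begin{equation}\label{eq:h}
|h+2q| < 10^{-7}, \qquad |h'| < 7.4\cdot10^{-4}, \qquad |h''| < 5\cdot10^{-3}.
\end{equation}
Put $y_0 = \sqrt7/4$. Then $f'' = -(y-y_0)^{-2}-(y+y_0)^{-2}$. On the disk $|y-y_1| \leq 10^{-3}$, this gives $|f''+1.457| < 0.01$. So $|f'| > 1.4\cdot10^{-3}$ on the boundary of the disk. By Rouch\'e's theorem, $f'+h'$ has a zero $y_*$ inside.

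Both $|f(y_*)-f(y_1)|$ and $|h(y_*)-h(y_1)|$ are less than $7.4\cdot10^{-7}$. Hence
\[
\bigl|(f+h)(y_*)-f(y_1)+2ie^{-2\pi y_1}\bigr| < 2\cdot10^{-6}.
\]
Taking real and imaginary parts gives the claim.
\end{proof}

Write $y = a-ib$, so that $\tau = \frac14+b+ia$. Let $a_* = \re y_*$. We take for $\mathcal P$ the part of the boundary of the rectangle
\[
|b| \leq \tfrac12, \qquad 0.4 \leq a \leq a_*,
\]
that lies outside the circle. It starts at $\tau = \sqrt{0.34}+0.4i$, runs counterclockwise, and ends at $\tau = -\frac14+iy_0$.

\begin{lm}\label{lm:path}
The minimum of $|s|$ on $\mathcal P$ is attained only at $y_*$, and it is non-degenerate.
\end{lm}
\begin{proof}
On the top side, $a_*-y_0 > 0.89 > |b|$. So $\re(y-y_0)^{-2} > 0$. Also $\re(y+y_0)^{-2} > 0.17$. By~\eqref{eq:h},
\[
\partial_b^2\log|s| = -\re(f''+h'') > 0.16 .
\]
Thus $\log|s|$ is strictly convex on this side, with its minimum at $y_*$. It remains to show that $|s|/4\pi > 0.173$ on the other sides. On all of them $|q| < 0.082$.

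On the vertical sides, $q$ is purely imaginary. So $|1-q^j| \geq 1$ unless $4 \mid j$, and $|\Pi| > 0.999$. Furthermore,
\[
\bigl|y^2-\tfrac7{16}\bigr| = \sqrt{\bigl(a^2-\tfrac3{16}\bigr)^2+\tfrac7{16}} > \frac{a^2+0.47}{\sqrt2}.
\]
The function $(a^2+0.47)e^{-\pi a/2}/\sqrt2$ is decreasing, because $1/\sqrt{0.47} < \pi/2$. Its value at $a = 1.56$ exceeds $0.177$. So $|s|/4\pi > 0.176$.

On the bottom side, $a = 0.4$ and $b^2 > 0.11$. So
\[
\bigl|y^2-\tfrac7{16}\bigr|^2 = \bigl(b^2+(a-y_0)^2\bigr)\bigl(b^2+(a+y_0)^2\bigr) > 0.178\cdot1.236 > 0.22 .
\]
Since $e^{-0.2\pi} > 0.53$ and $|\Pi| > 0.8$, we get $|s|/4\pi > 0.19$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
At $y_*$ we have $|F-1| < 0.01$ and $|g| < 0.09$, so $|\lambda| > 10$. Since $(\delta\lambda)^2 = \lambda^4-256$, the form $d\lambda$ does not vanish there. By Lemma~\ref{lm:path} and the saddle point method,
\[
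\int_{\mathcal P}s^{-n}\,d\lambda = \rho^{-n}e^{in\varphi}n^{-1/2}\bigl(K+O(1/n)\bigr)
\]
with $K \neq 0$. Substituting in~\eqref{eq:contour} with $n = k-1$ gives the asymptotic formula.

Let $1 \leq m \leq 3000$. Then $0 < m(\varphi-3\pi/8) < \pi/8$, so $m\varphi \notin \pi\Z$. It follows that, along any residue class modulo $m$, the sequence $\sin(k\varphi+\varphi_0)$ has mean $0$ and mean square $1/2$. Its positive and negative parts therefore both have mean at least $1/4$ in the limit. So it is infinitely often greater than $1/5$ and infinitely often less than $-1/5$. This proves~\ref{it:signs}.

Take $m = 8$. Along the multiples $k$ of $8$ with $|\sin(k\varphi+\varphi_0)| > 1/5$, we have $|\ogw_{k-1,k-1}| = O(|\ogw_{k,k}|/k)$. This proves~\ref{it:mono}.
\end{proof}

\section{Denominators}\label{sec:arith}

We continue with $C = \tr$.

\begin{lm}\label{lm:exist}
Let $\lambda_0,B,B'$ be rational numbers with $\Delta(\lambda_0) \neq 0$ and $\lambda_0B+2B' \neq 0$. There is a system of numbers satisfying Proposition~\ref{prop:axioms} with these basic invariants.
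\end{lm}
\begin{proof}
The system~\eqref{eq:system} is regular at $\lambda_0$. Take the solution $(\psi_0,\ldots,\psi_3)$ with value $(0,0,B,B')$ there, and put $S = -\psi_0$. The equation for $j = 0$ gives $\psi_1 = -\lambda S$. The computation in Proposition~\ref{prop:ode} gives $\Delta(\lambda_0)S'(\lambda_0) = -(\lambda_0B+2B') \neq 0$.

By the closed WDVV equations, the system $\Psi_{uv} = -\partial_\lambda\Psi_{u\star v}$ is integrable. So the series $\Psi$ of Lemma~\ref{lm:dyson} solves it. Since $\star$ is homogeneous and independent of $t_0$, the series $\partial_{t_0}\Psi+\Psi_\lambda$ and $E\Psi+\lambda\Psi_\lambda$ solve it too. By construction they vanish to first order along $t = 0$, so they vanish identically.

By Lemma~\ref{lm:legendre}, the inverse Legendre transform $\Omega$ satisfies~\eqref{eq:wdvv} and~\eqref{eq:euler}. Assign to each coefficient the degree $\beta$ prescribed by the degree axiom, and extend to $\Gd$ by wall-crossing. Then~\eqref{eq:euler} gives the unit, zero and divisor axioms. The second open WDVV equation, which expresses associativity, follows from~\eqref{eq:wdvv} when $\Omega_{ss} \neq 0$. This observation is due to Alcolado~\cite{Alc}; see also~\cite{Alm}.
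\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:arith}]
By Remark~\ref{rem:same}, the invariants of~\cite{HKSSS} are the counts described in Section~\ref{ssec:enum}. The constraints $\Gamma_j = \gamma^j/4^j$ are integral up to powers of $2$. Linking numbers lie in $\frac14\Z$, and so do the values of $P$ on integral classes, by Lemma~\ref{lm:top}. This proves hypothesis (I).

Apply Lemma~\ref{lm:exist} to the three triples
\[
(\lambda_0,B,B') = (0,4,64), \quad (3,0,64), \quad (3,4,-4).
\]
Each differs from the true triple $(3,4,64)$ in exactly one entry, and for each of them $\lambda_0B+2B'$ is a power of $2$. The recursions of~\cite[Theorem 1 and Corollary 1.1]{HKSSS} apply to any system satisfying Proposition~\ref{prop:axioms} with $\ogw_{2,0}(\Gamma_2,\Gamma_2) \neq 0$. Their coefficients lie in $\Z[1/2]$, and their only division is by
\[
\ogw_{2,0}(\Gamma_2,\Gamma_2) = \tfrac12\ogw_{2,0}(\Gamma_3)-\tfrac1{16}\ogw_{1,1}\,\ogw_{1,0}(\Gamma_2) = \frac{\lambda_0B+2B'}{256}.
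\]
So all three systems take values in $\Z[1/2]$. Hence no basic invariant is determined by the other two together with the formal properties and hypothesis (I).
\end{proof}

\end{document}
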